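\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\sv{\mathcal V}
\def\st{\mathcal T}
\def\sh{\mathcal H}
\def\sx{\mathcal X}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\vcd}{vcd}

\begin{document}

\title{Automorphisms of arbitrary Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute $\Aut(W)$, up to finite index, for every finitely generated Coxeter group $W$. It is an iterated semidirect product of $\Inn(W)$ with one group for each conjugacy class of minimal separating sets in the Coxeter diagram, and each of these groups is described in terms of the normalizer of the separating set. We deduce a characterization of the Coxeter groups for which $\Out(W)$ is finite, and a formula for the virtual cohomological dimension of $\Out(W)$.
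\end{abstract}

\maketitle

\section{Introduction}

Let $(W,S)$ be a \emph{Coxeter system} with $S$ finite, and let $m_{st}$ be the order of $st$. Its \emph{diagram} $\sv$ is the graph on $S$ in which distinct vertices $s,t$ are joined, by an edge labeled $m_{st}$, when $m_{st}<\infty$. A subset $I\subseteq S$ generates a \emph{standard parabolic subgroup} $W_I$, whose conjugates are called \emph{parabolic subgroups} of rank $|I|$.

Bahls \cite{Ba} computed $\Aut(W)$ under four hypotheses: $\sv$ is connected, its labels are even, none of them is $2$, and no vertex cuts $\sv$ into more than two pieces. Up to finite index, he found a product of $\Inn(W)$ with subgroups of the centralizers of separating vertices and edges. Our purpose is to remove all four hypotheses. We borrow his terms \emph{junction} and \emph{unit}, and adapt their meanings to the general case.

For $C\subseteq S$, a component of $\sv\setminus C$ is \emph{full} if it contains a neighbor of each vertex of $C$. We call $C$ a \emph{junction} if there are at least two full components. Thus the junctions are the minimal separators of graph theory. They may generate infinite subgroups, and $\emptyset$ is a junction when $\sv$ is disconnected.

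Fix a junction $C$. A subset of $S$ is \emph{$C$-small} if it is conjugate in $W$ to a subset of $C$. Consider the maximal subsets of $S$ in which no two elements are separated in $\sv$ by a $C$-small set. Those which contain a conjugate of $C$ are the \emph{units} $U_1,\dots,U_n$ of $C$. Choose a conjugate $C^i\subseteq U_i$ of $C$ and put
\[
Z_i=N_{W_{U_i}}(W_{C^i})/W_{C^i},\qquad G(C)=N_W(W_C)/W_C .
\]
Presentations of these groups can be read from the diagram \cite{BH2}, and they are commensurable with the corresponding centralizers. (Groups are \emph{commensurable} if they have isomorphic subgroups of finite index.) We shall see that $n\geq2$ and
\[
G(C)\cong Z_1*\cdots*Z_n .
\]
Some factors may be trivial, but they must still be counted.

For a tuple $g=(g_1,\dots,g_n)$ in this free product, let $\theta_g$ be the endomorphism which conjugates $Z_i$ by $g_i$. The tuples for which $g_1=1$ and $\theta_g$ is an automorphism form a group
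\[
\Sigma(C)=\Sigma(Z_1,\dots,Z_n),\qquad (gh)_i=\theta_g(h_i)\,g_i .
\]
One may equally allow any $g_1$ and factor out the constant tuples, so the numbering of the units is immaterial. This is a slight variant of the symmetric automorphism group of a free product, as studied in \cite{MM}. For $n=2$ it is simply $Z_1\times Z_2$.

\begin{theorem}\label{main}
Let $(W,S)$ be any Coxeter system of finite rank. Let $C_1,\dots,C_r$ represent the conjugacy classes of junctions, with $|C_1|\leq\dots\leq|C_r|$. Then $\Aut(W)$ has a subgroup of finite index of the form
\[
\Inn(W)\rtimes\bigl(\Gamma_1\rtimes(\Gamma_2\rtimes(\cdots\rtimes\Gamma_r))\bigr),
\]
where $\Gamma_j$ is torsion-free and commensurable with $\Sigma(C_j)$. For $i<j$, the groups $\Gamma_i$ and $\Gamma_j$ commute unless $C_i$ is $C_j$-small.
\end{theorem}

The elements of $\Gamma_j$ will be described in Section 6; each restricts to a conjugation on every unit of $C_j$. When each junction with infinite centralizer has two units, the factors are virtually products of centralizers, as in \cite{Ba}.

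Carette \cite{Car} records the problem of deciding which Coxeter groups have infinite $\Out(W)$, along with the question, from Bestvina's list, of whether this is always explained by a Dehn twist of infinite order. Here a \emph{Dehn twist} of $A*_PB$ is the identity on $A$ and conjugates $B$ by an element of $A$ centralizing $P$. For Coxeter groups we can answer both.

\begin{corollary}\label{finite}
$\Out(W)$ is infinite if and only if there is a junction $C$ for which either some $Z_i$ is infinite, or $n\geq3$ and at least two of the $Z_i$ are nontrivial. In that case some Dehn twist over $W_C$ has infinite order in $\Out(W)$.
\end{corollary}

For example, let $\sv$ be a path with labels $4,3,4$. Its two cut vertices are conjugate, its edges are the three units, and the $Z_i$ have orders $2,1,2$. So $\Out(W)$ is infinite. With labels $4,4,4$ it is finite.

Write $\vcd_k$ for virtual cohomological dimension over $k$.

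\begin{corollary}\label{dim}
For every field $k$,
\[
\vcd_k\Out(W)=\sum_{C}\Bigl(\bigl(n(C)-2\bigr)\vcd_kG(C)+\sum_{i=1}^{n(C)}\vcd_kZ_i(C)\Bigr),
\]
where $C$ runs over $C_1,\dots,C_r$. The dimension over $\mathbb Z$ is the maximum of this sum over the prime fields.
\end{corollary}

The next statement contains Corollary 1.4 of \cite{Ba}, which is the even case with all $n_s=2$.

\begin{corollary}\label{large}
Suppose that $\sv$ is connected and has no label $2$. Then $\Out(W)$ is commensurable with the direct product of the groups $\Sigma(\{s\})$, one for each conjugacy class of cut vertices $s$. Suppose further that all labels are even. Then the factors $Z_i$ at $s$ are free powers of $\mathbb Z/2$, and
\[
\vcd\Out(W)=\sum_s(n_s+b_s-2),
\]
where $\sv\setminus\{s\}$ has $n_s$ components, $b_s$ of which contain more than one neighbor of $s$.
\end{corollary}

\begin{corollary}\label{tits}
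For every $W$, each subgroup of $\Aut(W)$ or of $\Out(W)$ is virtually solvable or contains a nonabelian free group.
\end{corollary}

Let us compare these results with earlier work. Beyond \cite{Ba}, the group $\Aut(W)$ has been described for right-angled groups \cite{Mu} and for connected triangle-free diagrams with no label $2$ \cite{Cr}, among others. The group $\Out(W)$ is finite when $\sv$ is complete \cite{HRT} or twist-rigid \cite{CP}, and criteria for finiteness were known for right-angled groups \cite{GPR} and hyperbolic groups (see \cite{Le,Car}). Corollary \ref{tits} was known for right-angled groups \cite{SS} and for virtually compact special groups \cite{F1}. For arbitrary $W$, Carette \cite{Car} showed that $\Out(W)$ is virtually torsion-free and virtually lifts to $\Aut(W)$. Most recently, Fioravanti \cite{F2} proved M\"uhlherr's twist conjecture, and deduced that $\Aut(W)$ has a computable finite generating set. We do not use the twist conjecture. Unlike the generating set of \cite{F2} and the normal form in Section 5 of \cite{Ba}, our description concerns only a subgroup of finite index.

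Several ideas below come from elsewhere. Section 2 rests on the visual decompositions of Mihalik and Tschantz \cite{MT}, which \cite{F2} also combines with JSJ theory to find subgroups that are parabolic for many generating sets at once. Section 3 follows the approach to trees of \cite{GL1,GL2}. For right-angled Artin groups there is a recursive decomposition of the outer automorphism group \cite{DW}, and the idea of adding dimensions over a field along such a decomposition is taken from \cite{DSW}.

\section{Normalizers and junctions}

We write $N_V(P)$ and $Z_V(P)$ for normalizers and centralizers. A coset $wW_I$ is a \emph{residue}. Roots are taken in the standard geometric representation. We use the following known facts; see \cite{Bo,Da} for background.

\begin{itemize}
\item[(P1)] Intersections of parabolic subgroups are parabolic. If $W_I$ stabilizes the residue $wW_K$, with shortest element $w$, then $w^{-1}$ takes the simple roots of $I$ to simple roots of $K$ \cite{So}. In particular, a proper inclusion of parabolic subgroups increases the rank.
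\item[(P2)] $N_W(W_I)$ is the semidirect product of $W_I$ with the stabilizer of its set of simple roots \cite{BH2}. So $N_W(W_I)/W_I$ embeds in $W$, and $Z_W(W_I)$ maps to it with finite kernel and with image of finite index.
\item[(P3)] If some $w\neq1$ takes the simple roots of $I$ to simple roots, then $W_I$ has finite index in $W_{I\cup\{s\}}$ for some $s\notin I$ \cite{De}.
\item[(P4)] Let $E$ be the union of the irreducible components of $I$ which generate infinite groups, and let $L$ consist of the elements of $S\setminus E$ commuting with $E$. The commensurator of $W_I$ is $W_E\times W_L$ \cite{Pa}.
\end{itemize}

Call $I$ \emph{saturated} in $J\supseteq I$ if $W_I$ has infinite index in $W_{I\cup\{s\}}$ for every $s\in J\setminus I$.

\begin{lemma}\label{par}
Let $I\subseteq J\subseteq S$.
\begin{itemize}
\item[(a)] The residues in $W_J$ stabilized by $W_I$ form finitely many $N_{W_J}(W_I)$-orbits.
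\item[(b)] If $I$ is saturated in $J$, then $W_I$ is self-normalizing in $W_J$, and every parabolic subgroup between $W_I$ and $W_J$ is standard.
\item[(c)] A subgroup of $W_J$ containing $W_I$ with finite index lies in a parabolic subgroup of $W_J$ with the same property.
\end{itemize}
\end{lemma}

\begin{proof}
We may take $J=S$. Write a residue stabilized by $W_I$ as $wW_K$, with $w$ shortest. Its orbit is determined by the subsets $w^{-1}Iw\subseteq K$ of $S$, which proves (a). If $I$ is saturated, then $w=1$ by (P3), which proves (b). By (P4), a subgroup as in (c) is the product of $W_E$ with a finite subgroup of $W_L$, and the latter lies in a finite parabolic subgroup of $W_L$.
\end{proof}

A \emph{$W$-tree} is a simplicial tree on which $W$ acts without inversions. A subgroup is \emph{elliptic} if it fixes a vertex. A tree $T$ \emph{dominates} $T'$ if its elliptic subgroups are elliptic in $T'$, or equivalently if its vertices map equivariantly to those of $T'$. We need the refinement construction of \cite[Section 2]{GL2}:

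\begin{itemize}
\item[(R)] If the edge stabilizers of $T$ are elliptic in $T'$, some $W$-tree dominates both.
\end{itemize}

A \emph{tree decomposition} of a graph on $S$ is a finite tree $\st$ whose vertices carry subsets of $S$, called \emph{bags}, such that each edge of the graph lies in a bag and the bags containing any given $s$ span a nonempty subtree. By Helly's property for subtrees, a set lies in a bag as soon as any two of its elements share a bag. The \emph{adhesion} of an edge of $\st$ is the intersection of its two bags. It separates any two vertices outside it which occur on opposite sides of the edge, and two vertices which share no bag are separated in this way by some edge.

A tree decomposition of $\sv$ expresses $W$ as the tree product of the subgroups generated by the bags. In the resulting Bass--Serre tree, $W_I$ is elliptic exactly when $I$ lies in a bag. Call the decomposition \emph{reduced} if no bag lies in a neighboring bag. Then no vertex stabilizer fixes an edge. Hence the vertex stabilizers are self-normalizing and are the maximal elliptic subgroups, and we identify each vertex with its stabilizer.

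A graph is \emph{chordal} if it has no induced circuit of length greater than three. The chordal graphs are the intersection graphs of finite families of subtrees of a tree \cite{Ga}. Each has a \emph{clique tree}, that is, a reduced tree decomposition whose bags are its maximal cliques, and the adhesions of any clique tree are exactly the junctions of the graph \cite{BP}. A \emph{minimal triangulation} of $\sv$ is a minimal chordal graph $\Delta\supseteq\sv$ on $S$. A set is a junction of $\sv$ if and only if it is a junction of some minimal triangulation \cite{PS}. We write $T_\Delta$ for the $W$-tree given by a clique tree of a minimal triangulation $\Delta$.

\begin{lemma}\label{max}
\begin{itemize}
\item[(a)] Every $W$-tree is dominated by some $T_\Delta$.
\item[(b)] Any $W$-tree which dominates $T_\Delta$ is dominated by $T_\Delta$.
\item[(c)] $\Aut(W)$ permutes the conjugacy classes of the groups $W_\Omega$, where $\Omega$ ranges over the maximal cliques of minimal triangulations. It also permutes those of the groups $W_C$, where $C$ ranges over the junctions.
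\end{itemize}
\end{lemma}

\begin{proof}
Given a $W$-tree $T$, join two elements of $S$ if they fix a common vertex. This defines a chordal graph $\sv_T\supseteq\sv$. By Helly's property $T_\Delta$ dominates $T$ whenever $\Delta\subseteq\sv_T$, which proves (a); compare \cite{MT}. If $T$ dominates $T_\Delta$, then $\sv_T\subseteq\Delta$. Minimality gives equality, and (b) follows.

Let $T$ be obtained from $T_\Delta$ by composing the action with an automorphism. By (a) and (b), it has the same elliptic subgroups as some $T_{\Delta'}$, and therefore the same vertex stabilizers. Let $e=[V,V']$ be an edge of $T$. Its stabilizer $V\cap V'$ fixes the segment from $V$ to $V'$ in $T_{\Delta'}$. Some edge of that segment has ends which lie, in $T$, on opposite sides of $e$. The stabilizer of this edge fixes $e$, so it equals $V\cap V'$. This proves (c).
\end{proof}

\section{Conjugating elements for the units of a junction}

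Fix a junction $C$, and put $P=W_C$, $N=N_W(P)$ and $G=N/P$. Call a subgroup \emph{$C$-small} if it is conjugate into $P$. By (P1) this agrees with our usage for subsets of $S$.

\begin{lemma}\label{units}
Let $\Delta$ be a minimal triangulation with a junction conjugate to $C$. In a clique tree of $\Delta$, contract every edge whose adhesion is not $C$-small, merging the bags at its ends. The result is a reduced tree decomposition with the following properties.
\begin{itemize}
\item[(a)] Its Bass--Serre tree dominates every $W$-tree with $C$-small edge stabilizers.
\item[(b)] Its bags are the maximal subsets of $S$ in which no two elements are separated by a $C$-small set. In particular they do not depend on any choices.
\item[(c)] A clique of $\Delta$ contained in a bag $U$ lies in one of the maximal cliques which were merged to form $U$.
\end{itemize}
\end{lemma}

\begin{proof}
The surviving adhesions are unchanged, so the decomposition is reduced. Let $T$ have $C$-small edge stabilizers. These are elliptic in $T_\Delta$, so $T_\Delta$ dominates $T$ by (R) and Lemma \ref{max}(b). If the ends of an edge have distinct images under an equivariant map $T_\Delta\to T$, its stabilizer fixes an edge of $T$ and is $C$-small. So the map factors through the contraction, proving (a).

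A $C$-small set separating $s$ from $t$ gives an amalgam over a $C$-small subgroup in which $\langle s,t\rangle$ is not elliptic. By (a), $s$ and $t$ then share no bag. Conversely, vertices which share no bag are separated by an adhesion. This proves (b). For (c), apply Helly's property in the clique tree to the subtree contracted to $U$ and the subtrees belonging to the vertices of the given clique.
\end{proof}

For each conjugacy class of junctions we fix one such decomposition $\st_C$, with Bass--Serre tree $T_C$. By (a), an automorphism which preserves the conjugacy class of $P$ preserves the family of elliptic subgroups of $T_C$, and so permutes its vertices. It need not preserve adjacency.

Call an edge of $\st_C$ \emph{principal} if its adhesion is conjugate to $C$. Let $Y\subseteq T_C$ be the subtree fixed by $P$. By (P1), every edge of $Y$ has stabilizer exactly $P$, so two edges of $Y$ in the same $W$-orbit are in the same $N$-orbit. Thus $Y/N\to\st_C$ is injective on edges. A map from a connected graph to a tree with this property is an embedding. Its image consists of the units and the principal edges.

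Lift $Y/N$ to a subtree $Y_0\subseteq Y$, with vertices $V_1,\dots,V_n$, where $V_i$ is conjugate to $W_{U_i}$. Note that $n\geq2$. Since $Y/N$ embeds, the conjugates of $P$ inside $V_i$ are all conjugate in $V_i$, and we may identify $Z_i$ with $N_{V_i}(P)/P$. As $G$ acts on $Y$ with trivial edge stabilizers,
\[
G=Z_1*\cdots*Z_n .
\]
Extend $Y_0$ to a lift of the whole of $\st_C$. Let $H_i$ be generated by the vertices of this lift whose nearest point in $Y_0$ is $V_i$. Then
\begin{equation}\label{amalgam}
W=H_1*_P\cdots*_PH_n .
\end{equation}
Write $\Sigma=\Sigma(C)$.

\begin{lemma}\label{lift}
\begin{itemize}
\item[(a)] If $G_0$ is normal of finite index in $G$, the elements of $\Sigma$ with all entries in $G_0$ form a subgroup of finite index. In particular $\Sigma$ is residually finite.
\item[(b)] Let $g=(1,g_2,\dots,g_n)$ be a tuple in $Z_W(P)$ whose image in $G^n$ lies in $\Sigma$. There is an automorphism $\tau_g$ of $W$ which conjugates each $H_i$ by $g_i$.
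\end{itemize}
\end{lemma}

\begin{proof}
Let $Q=G/G_0$. The rule $(\pi,(q_i))\cdot g=(\pi\theta_g,(\pi(g_i)q_i))$ defines an action of $\Sigma$ on the finite set $\operatorname{Hom}(G,Q)\times Q^n$; here $G$ is finitely generated by \cite{BH2}. The set in (a) is the stabilizer of $(\pi_0,(1,\dots,1))$, where $\pi_0$ is the quotient map. By (P2), $G$ is residually finite, so (a) follows.

By \eqref{amalgam}, $\tau_g$ exists as an endomorphism. It fixes $P$ pointwise, maps $N$ into itself, and induces $\theta_g$ on $G$. By (a) and (P2), the inverse of $g$ in $\Sigma$ also lifts to a tuple $h$ in $Z_W(P)$. The composite $\tau_g\tau_h$ conjugates $H_i$ by $\tau_g(h_i)g_i$, which lies in $P$. It therefore restricts to an automorphism of each $H_i$, and is an automorphism of $W$. The same holds for $\tau_h\tau_g$.
\end{proof}

\section{The relative position of adjacent units}

A \emph{frame} at a vertex $V$ of $Y$ is a pair $(V,X)$, where $X$ is maximal among the subgroups of $V$ containing $P$ with finite index. By Lemma \ref{par}, $X$ is parabolic, and $G$ has finitely many orbits of frames.

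We now fix a subgroup $O$ of finite index in $\Out(W)$ such that:
\begin{itemize}
\item[(O1)] $O$ is torsion-free and lifts to a subgroup of $\Aut(W)$;
\item[(O2)] each element of $O$ restricts to a conjugation on $W_K$, for every clique $K$ of $\sv$;
\item[(O3)] for every junction, $O$ preserves the conjugacy class of each triple $(P,V,X)$ with $(V,X)$ a frame.
\end{itemize}
Condition (O1) can be met by \cite{Car}. Condition (O2) can be met because the subgroups generated by maximal cliques represent the conjugacy classes of maximal subgroups with property FA \cite{MT}, and have finite outer automorphism groups \cite{HRT}. For (O3), the stabilizer of the class of $P$ has finite index by Lemma \ref{max}, and it permutes the finitely many classes of triples.

Let $e$ be a principal edge of $\st_C$, with ends $U,U'$ and adhesion $C_e$. Choose a maximal set $M$ such that $C_e\subseteq M\subseteq U$ and $[W_M:W_{C_e}]<\infty$, and choose $M'\subseteq U'$ likewise. These sets are saturated in $U$ and $U'$. Let $\mu_e$ be the conjugacy class of the quadruple
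\[
(W_U,\,W_M,\,W_{U'},\,W_{M'}).
\]
The family $\mu_C=(\mu_e)_e$ is the \emph{configuration} at $C$. By Lemma \ref{par}, $\mu_e$ is represented by a pair of frames $(f_{e,i},f_{e,j})$ at the ends $V_i,V_j$ of the corresponding edge of $Y_0$, and these frames have finite stabilizers in $G$.

Let $\sx$ be the set of all families, indexed by the principal edges, of $G$-orbits of pairs of frames at distinct vertices. Distinct vertices of $Y$ intersect in $P$, so two such pairs are conjugate in $W$ only if they are in the same $G$-orbit. We may thus regard $\mu_C$ as a point of $\sx$, and the stabilizer in $\Out(W)$ of the class of $P$ acts on $\sx$. The group $\Sigma$ acts on frames, and hence on $\sx$, by
\begin{equation}\label{act}
g\cdot(xf)=\theta_g(x)g_if\qquad(x\in G,\ f\text{ a frame at }V_i).
\end{equation}
This is well defined because $\theta_g(z)g_i=g_iz$ for $z\in Z_i$.

Finally, let $D_C$ consist of the elements of $O$ which restrict to a conjugation on every vertex stabilizer of $T_C$. It is normal in $O$, since $O$ permutes these subgroups.

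\begin{proposition}\label{one}
\begin{itemize}
\item[(a)] $O\mu_C\subseteq\Sigma\mu_C$.
\item[(b)] The stabilizer of $\mu_C$ in $\Sigma$ is finite.
\item[(c)] $D_C$ induces the same group of permutations of $\sx$ as some subgroup of finite index in $\Sigma$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) By (O3), an element of $O$ has a representative $\phi$ preserving $P$ and $V_1$. Then $\phi$ takes $V_i$ to its translate by some $g_i\in G$, with $g_1=1$. The induced automorphism of $G$ takes $Z_i$ to $g_iZ_ig_i^{-1}$. So $G$ is the free product of these conjugates, and $g\in\Sigma$. The permutation $g^{-1}\phi$ of the frames preserves each $G$-orbit, and preserves the set of frames at each $V_i$. Hence it takes $f_{e,i}$ to $z_{e,i}f_{e,i}$ for some $z_{e,i}\in Z_i$.

Since $Y_0$ is a tree, we can define a tuple $h$ by requiring that $h_1=1$ and $h_iz_{e,i}^{-1}=h_jz_{e,j}^{-1}$ for each edge $e=[V_i,V_j]$. This common element carries $[V_i,V_j]$ to an edge joining $h_iV_i$ and $h_jV_j$. The vertices $h_iV_i$ therefore span another lift of $Y/G$, and so $h\in\Sigma$. The same element carries $(z_{e,i}f_{e,i},z_{e,j}f_{e,j})$ to $(h_if_{e,i},h_jf_{e,j})$. Thus $g^{-1}\phi\mu_C=h\mu_C$.

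(b) If $g$ fixes $\mu_e$, then $g_i^{-1}g_j$ lies in the product of the finite stabilizers of $f_{e,i}$ and $f_{e,j}$. As $g_1=1$ and $Y_0$ is connected, only finitely many $g$ fix $\mu_C$.

(c) An element of $D_C$ has a representative which conjugates $V_i$ by some $g_i\in W$, with $g_1=1$. The $g_i$ centralize $P$, and the induced automorphism of $G$ is $\theta_g$. So $g$ defines an element of $\Sigma$, and the action on frames is \eqref{act}. Conversely, by Lemma \ref{lift} and (P2), all elements of a subgroup of finite index in $\Sigma$ arise in this way from automorphisms $\tau_g$. These belong to the group of outer automorphisms which restrict to conjugations on all vertex stabilizers of $T_C$, and $D_C$ has finite index in that group.
\end{proof}

The next proposition allows us to treat the junctions one at a time, even when they cross each other.

\begin{proposition}\label{other}
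If the junction $C'$ is not $C$-small, then $D_C$ fixes every point of $O\mu_{C'}$.
\end{proposition}

\begin{proof}
Since $D_C$ is normal, it is enough to show that $\tau\in D_C$ fixes $\mu_e$ for each principal edge $e$ of $\st_{C'}$. We may assume that $e$ has adhesion $C'$.

Say that an edge of $\st_C$, with adhesion $A$, \emph{cuts} $C'$ if $C'\setminus A$ has vertices on both sides of it. Two such vertices can be joined through any full component of $\sv\setminus C'$. Hence $A$ contains vertices $u,u'$ from distinct components $K,K'$ of $\sv\setminus C'$. In the tree of the amalgam $W_{K\cup C'}*_{W_{C'}}W_{S\setminus K}$, the shortest path between the fixed sets of $u$ and $u'$ is an edge with stabilizer $W_{C'}$. It follows that
\begin{equation}\label{cross}
Z_W(W_A)\leq W_{C'}.
\end{equation}

Contract the edges of $\st_C$ which cut $C'$, and let $\overline T$ be the Bass--Serre tree of the new decomposition. Any two vertices of $C'$ now share a bag, so $C'$ lies in a bag $B$. This bag is unique, since $C'$ is not $C$-small. On each bag that was merged into $B$, the automorphism $\tau$ is a conjugation. Choose a representative for which one of the conjugating elements is $1$. Those of neighboring bags differ by an element centralizing the adhesion, so by \eqref{cross} they all lie in $W_{C'}$. Then $\tau(W_{C'})\leq W_{C'}$, with equality by (O3) and (P1). Consequently
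\begin{equation}\label{inv}
\tau(W_I)=W_I\quad\text{whenever }C'\subseteq I\subseteq B.
\end{equation}

Let $U$ be either end of $e$, and let $M\subseteq U$ be the set chosen there. The group $W_M$ contains $W_{C'}$ with finite index, so it is elliptic in $\overline T$. Thus $M\subseteq B$, and $\tau$ preserves $W_M$.

It remains to treat $W_U$. The edge stabilizers of $T_{C'}$ are elliptic in $\overline T$, so some $T_\Delta$ dominates both trees. Each edge of $\Delta$ lies in a bag of $\st_{C'}$, and so cannot join distinct components of $\sv\setminus C'$. Hence $C'$ is a junction of $\Delta$, and in particular a nonmaximal clique. By Lemma \ref{units}, there is a maximal clique $\Omega$ of $\Delta$ with $C'\subsetneq\Omega\subseteq U$. As $W_\Omega$ is elliptic in $\overline T$, we have $\Omega\subseteq B$, so $\tau$ preserves $W_\Omega$ by \eqref{inv}. But $W_\Omega$ is not $C'$-small, so $W_U$ is the only vertex of $T_{C'}$ which contains it. Therefore $\tau$ preserves $W_U$.
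\end{proof}

\section{Automorphisms which preserve every configuration}

The following is the main step in the proof of Theorem \ref{main}.

\begin{proposition}\label{rigid}
Only the identity of $O$ fixes $\mu_C$ for every junction $C$.
\end{proposition}

We first recall some geometry. Elements of $W$ are \emph{chambers}. Each reflection has a \emph{wall}, and a root $\alpha$, with reflection $r_\alpha$, is identified with the half-space $\{w: w^{-1}\alpha>0\}$. We say that a wall \emph{belongs} to a subgroup if its reflection does. The walls separating chambers of $wW_J$ are those belonging to $wW_Jw^{-1}$. A chamber $w$ \emph{touches} the reflection $r$ if $w^{-1}rw\in S$. The walls of distinct reflections $r,t$ \emph{cross} if $rt$ has finite order. This happens exactly when there are chambers touching $r$ on both sides of the wall of $t$.

Let $(\ ,\ )$ be the invariant form, with $(\alpha,\alpha)=1$ for roots. Two walls cross if and only if their roots satisfy $|(\alpha,\beta)|<1$, and only finitely many such values occur. If $\alpha\subsetneq\beta$, then $(\alpha,\beta)\geq1$. For these facts see \cite{BH1}. Every nonsimple positive root is lowered in height by some simple reflection, and by the above it is lowered by a definite amount. So there are only finitely many positive roots of bounded height. Finally, the size of a family of pairwise crossing walls is bounded \cite{NR}.

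Our first lemma is a standard argument from the theory of imaginary cones; compare \cite{Fu}, and see \cite{Cap} for related results on nested walls.

\begin{lemma}\label{two}
Let $\alpha\subsetneq\beta$ be roots, and let $v$ be the vector $\beta-\alpha$.
\begin{itemize}
\item[(a)] If $(\alpha,\beta)>1$, the stabilizer of $v$ stabilizes a residue contained in $\beta\setminus\alpha$.
\item[(b)] If $(\alpha,\beta)=1$, then $r_\alpha$ and $r_\beta$ lie in an irreducible affine parabolic subgroup $Q$, and $v$ spans the radical of the form on the span of the roots of $Q$. Every reflection fixing $v$ lies in $Q$ or centralizes $Q$.
\end{itemize}
\end{lemma}

\begin{proof}
For a chamber $w\in\beta\setminus\alpha$, the vector $w^{-1}v$ is a sum of two positive roots. Choose $w$ to minimize its height, and translate so that $w=1$. We claim that $(v,\alpha_s)\leq0$ for every simple root $\alpha_s$. If $\alpha_s$ is $\beta$ or $-\alpha$, then $(v,\alpha_s)=1-(\alpha,\beta)\leq0$. Otherwise $s\in\beta\setminus\alpha$, and the claim follows from minimality. So the functional $-(v,\cdot)$ lies in the closed fundamental chamber of the Tits cone. The stabilizer of $v$ is therefore $W_I$, where $I=\{s:(v,\alpha_s)=0\}$.

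In case (a), neither $r_\alpha$ nor $r_\beta$ fixes $v$, so $W_I\subseteq\beta\setminus\alpha$. In case (b) we have $(v,v)=0$, so the support $J$ of $v$ lies in $I$. It is the union of the supports of two nonorthogonal roots, and hence is irreducible. It is affine, since the radical of its form contains the positive vector $v$. If $s\in I\setminus J$, then $(v,\alpha_s)=0$ forces $s$ to commute with $J$. Thus $W_I=W_J\times W_{I\setminus J}$, and we take $Q=W_J$.
\end{proof}

Let $\phi_1,\phi_2,\dots$ be automorphisms representing distinct elements of $O$. Fix a nonprincipal ultrafilter. In the rest of this section, assertions involving $m$, including boundedness, are meant to hold for almost all $m$. For each maximal set $F\subseteq S$ with $W_F$ finite, use (O2) to choose a sequence of chambers $p_F=(p_{F,m})$ such that $\phi_m$ is conjugation by $p_{F,m}$ on $W_F$.

Suppose that we are given sets of walls $\sh_m$. Call two sequences of chambers equivalent if the number of walls of $\sh_m$ separating their $m$th terms is bounded, and call the equivalence classes \emph{sites}. A generator $s$ \emph{visits} a site if the site contains a sequence whose $m$th term touches $\phi_m(s)$. A subset of $S$ visits a site if all its elements do. For instance, $F$ visits the site of $p_F$. If $s$ visits two sites, then the wall of $\phi_m(s)$ crosses unboundedly many walls of $\sh_m$.

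\begin{lemma}\label{sites}
The sets $\sh_m$ can be chosen so that the following hold.
\begin{itemize}
\item[(a)] The sequences $p_F$ do not all lie in one site.
\item[(b)] There is a site $o$ which is visited by every generator that visits two sites.
\item[(c)] Suppose that $I\subseteq S$ visits two sites, that $\phi_m(W_I)\leq V_m$ are parabolic subgroups, and that $\phi_m(W_I)$ has finite index in its normalizer in $V_m$. Then boundedly many walls of $\sh_m$ belong to $V_m$.
\end{itemize}
\end{lemma}

\begin{proof}
The elements $p_{F,m}^{-1}p_{F',m}$ determine $\phi_m$ up to an inner automorphism. So for some $F,F'$, unboundedly many roots contain $p_{F,m}$ but not $p_{F',m}$. Any two of these are nested or have crossing walls. By Ramsey's theorem we find among them a chain
\[
\alpha_1\subsetneq\alpha_2\subsetneq\dots\subsetneq\alpha_l
\]
whose length $l=l(m)$ is unbounded. Choose a root $\beta_s$ of each reflection $\phi_m(s)$. Passing to subchains, still of unbounded length, we may assume that:
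\begin{itemize}
\item if the wall of $\phi_m(s)$ crosses one wall of the chain, then it crosses all of them, and $(\beta_s,\alpha_k)$ is independent of $k$;
\item the numbers $(\alpha_j,\alpha_k)$ with $j\neq k$ are all greater than $1$, or all equal to $1$.
\end{itemize}

\vskip 2mm
\noindent{\bf Case 1.} \ The numbers $(\alpha_j,\alpha_k)$ are greater than $1$. Let $\sh_m$ consist of the walls of the chain. Then (a) is clear. If $s$ visits two sites, the wall of $\phi_m(s)$ crosses the whole chain. So some chamber of $\alpha_1$ touches $\phi_m(s)$, and $s$ visits the site of $p_F$. This gives (b).

In (c), the group $\phi_m(W_I)$ fixes all the vectors $\alpha_k-\alpha_j$. Suppose that $t$ walls of the chain belong to $V_m$. Conjugate $V_m$ to a standard parabolic subgroup, and apply Lemma \ref{two}(a) within it to consecutive pairs of these walls. We obtain $t-1$ disjoint residues of $V_m$ stabilized by $\phi_m(W_I)$. By Lemma \ref{par}(a), the total number of such residues is finite. It depends only on the conjugacy class of the pair $(\phi_m(W_I),V_m)$, and by (P1) there are finitely many classes. So $t$ is bounded.

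\vskip 2mm
\noindent{\bf Case 2.} \ The numbers $(\alpha_j,\alpha_k)$ equal $1$. Let $Q_m$ be the affine subgroup which Lemma \ref{two}(b) gives for $v=\alpha_2-\alpha_1$. Every reflection of the chain fixes $v$, and none centralizes $Q_m$, so all of them lie in $Q_m$. Let $\sh_m$ consist of \emph{all} walls belonging to $Q_m$. Again (a) is clear.

We may assume that the type of $Q_m$ is constant, and identify $Q_m$ with a fixed Euclidean reflection group. The walls of $\sh_m$ divide $W$ into pieces which correspond bijectively to its alcoves. Two sequences lie in the same site exactly when their alcoves stay a bounded distance apart.

Suppose that $s$ visits two sites. There are finitely many parallel classes of walls of $Q_m$. So among the walls crossed by that of $\phi_m(s)$ we can find two with roots $\gamma\neq\gamma'$ such that $(\gamma,\gamma')=1$ and $(\beta_s,\gamma)=(\beta_s,\gamma')$. Since $\gamma-\gamma'$ is isotropic, it is a multiple of $v$. Hence $\phi_m(s)$ fixes $v$, and it either centralizes $Q_m$ or lies in $Q_m$.

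If $\phi_m(s)$ centralizes $Q_m$, then the set of chambers touching it is $Q_m$-invariant, and $s$ visits every site. If it lies in $Q_m$, then $Q_m$ has crossing walls, so it has rank at least $3$ and its diagram is complete. By (O2), $\phi_m^{-1}$ then agrees on $Q_m$ with a conjugation $w\mapsto o_m^{-1}wo_m$. The chamber $o_m$ touches every $\phi_m(s)$ which lies in $Q_m$. This proves (b).

For (c), let $I$ visit the sites $x\neq y$, represented by points $x_m,y_m$ of Euclidean space. For $s\in I$ with $\phi_m(s)\in Q_m$, the hyperplane of $\phi_m(s)$ stays a bounded distance from both points, and its direction may be assumed constant. All of these hyperplanes are thus parallel to the limiting direction of $x_m-y_m$. So the linear parts of their reflections fix a common nonzero vector, and hence a nonzero vector of the translation lattice. The corresponding translation in $Q_m$ centralizes $\phi_m(W_I)$, because the remaining generators centralize $Q_m$. If unboundedly many walls of $\sh_m$ belonged to $V_m$, we would have $Q_m\leq V_m$, since the proper parabolic subgroups of $Q_m$ have bounded order. Then $\phi_m(W_I)$ would have infinite centralizer in $V_m$, contrary to the hypothesis and (P2).
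\end{proof}

\begin{proof}[Proof of Proposition \ref{rigid}]
Suppose that the statement fails. As $O$ is torsion-free, we may take the $\phi_m$ above to fix every configuration. Choose $\sh_m$ as in Lemma \ref{sites}. By part (a) the size of $\sh_m$ is unbounded, so part (c) with $V_m=W$ gives:
\begin{itemize}
\item[$(*)$] if $\phi_m(W_I)$ is parabolic and self-normalizing, $I$ visits at most one site.
\end{itemize}

Form a star whose center is $o$ and whose leaves are the other sites containing some $p_F$. Place at each of these sites the set of generators which visit it. Every vertex and edge of $\sv$ lies in some $F$, so by Lemma \ref{sites}(b) this is a tree decomposition of $\sv$. Let $T_\Delta$ dominate its Bass--Serre tree. Each maximal clique $\Omega$ of $\Delta$ then visits a site $x(\Omega)$. By $(*)$ and Lemma \ref{max}(c), it visits no other. Each $F$ lies in some $\Omega$, and $F$ is saturated in $S$, so $(*)$ shows that $x(\Omega)$ is the site of $p_F$. Hence the function $x$ is not constant.

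Among the edges of the clique tree whose ends have different sites, choose one whose adhesion $C$ is as large as possible. Then $C$ is a junction which visits two sites. Apply Lemma \ref{units} to $C$ and this clique tree. For a unit $U\supseteq C$, the maximal cliques which contain $C$ and are merged into $U$ span a nonempty subtree. Its adhesions contain $C$ properly, so $x$ is constant on it. Denote the value by $x(U)$.

The edge that we chose gives two units containing $C$ with different values of $x$. In our fixed decomposition $\st_C$, every adhesion on the path between these units contains $C$, and so equals $C$. Thus some principal edge $e$, with adhesion $C$, has ends $U,U'$ satisfying
\[
x(U)\neq x(U').
\]
Since $\phi_m$ fixes $\mu_e$, there is a chamber $q_m$ which conjugates each of $W_U$, $W_M$, $W_{U'}$, $W_{M'}$ to its image under $\phi_m$. Let $y$ be the site of $(q_m)$. We shall show that $x(U)=y$. By symmetry $x(U')=y$ as well, which will be a contradiction. We use the following observation:
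\begin{itemize}
\item[$(**)$] if $\phi_m(W_I)=q_mW_{J_m}q_m^{-1}$, and boundedly many walls of $\sh_m$ belong to this group, then $I$ visits $y$.
\end{itemize}
Indeed, each reflection of this group is touched by a chamber of $q_mW_{J_m}$, and only walls belonging to the group separate that chamber from $q_m$.

Recall that $C$ visits two sites and that $W_C$ has finite index in $W_M$. By Lemma \ref{sites}(c), boundedly many walls of $\sh_m$ belong to $\phi_m(W_M)$. So $M$ visits $y$, by $(**)$.

The group $W_M$ is elliptic in $T_\Delta$, because $W_C$ is. By Lemma \ref{units}(c), $M$ lies in one of the maximal cliques $\Omega$ merged into $U$, and so it also visits $x(\Omega)=x(U)$. Suppose that $x(U)\neq y$. Since $M$ is saturated in $U$, Lemmas \ref{par}(b) and \ref{sites}(c) show that boundedly many walls of $\sh_m$ belong to $\phi_m(W_\Omega)$. Moreover $q_m^{-1}\phi_m(W_\Omega)q_m$ is a parabolic subgroup between $W_M$ and $W_U$, so it is standard. By $(**)$, $\Omega$ visits $y$. But $\Omega$ visits only $x(U)$. Hence $x(U)=y$, as required.
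\end{proof}

\section{The structure of the automorphism group}

We can now prove Theorem \ref{main}. By (O1), it suffices to find the groups $\Gamma_j$ inside $O$. Write $\mu_j$ and $D_j$ for $\mu_{C_j}$ and $D_{C_j}$. Write $i\prec j$ if $i\neq j$ and $C_i$ is $C_j$-small. This implies $i<j$, and also $D_i\leq D_j$, by Lemma \ref{units}(a). Define
\[
\Gamma_j=\{\tau\in D_j:\ \tau\mu_i=\mu_i\text{ for all }i\neq j\}.
\]
By Proposition \ref{other}, only the indices $i\prec j$ impose a condition.

We first observe that, for any set $A$ of indices, the normal subgroup $\prod_{i\in A}D_i$ has finitely many orbits on $\prod_{i\in A}O\mu_i$. Indeed, by Proposition \ref{one}, $D_i$ can move the $i$th coordinate into a fixed finite set. We do this in decreasing order of $i$. By Proposition \ref{other}, no step disturbs the coordinates already treated.

Let $L=\prod_{i\prec j}D_i\leq D_j$. The observation shows that $L$ has finitely many orbits on the $D_j$-orbit of $(\mu_i)_{i\prec j}$. As $\Gamma_j$ is the stabilizer of this point in $D_j$,
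\begin{equation}\label{index}
[D_j:L\Gamma_j]<\infty .
\end{equation}
Now consider the action on $O\mu_j$. The group $L$ acts trivially by Proposition \ref{other}, and $\Gamma_j$ acts faithfully by Proposition \ref{rigid}. So $\Gamma_j$ embeds with finite index in the permutation group induced by $D_j$. By Proposition \ref{one}, that group is the quotient of a subgroup of finite index in $\Sigma(C_j)$ by a finite normal subgroup. Since $\Sigma(C_j)$ is residually finite, $\Gamma_j$ is commensurable with $\Sigma(C_j)$.

Next suppose that $i\neq j$ and $j\not\prec i$. Conjugating $\Gamma_i$ by an element of $\Gamma_j$ gives a subgroup of $D_i$. This subgroup fixes $\mu_k$ for $k\neq i,j$ because both groups do, and fixes $\mu_j$ because $D_i$ does. Thus $\Gamma_j$ normalizes $\Gamma_i$; in particular this holds whenever $i<j$. An element of $\Gamma_i\cap(\Gamma_{i+1}\cdots\Gamma_r)$ fixes every configuration, and so is trivial by Proposition \ref{rigid}. Therefore
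\[
\Gamma_1\cdots\Gamma_r=\Gamma_1\rtimes(\Gamma_2\rtimes(\cdots\rtimes\Gamma_r)).
\]
If $i<j$ and $i\not\prec j$, then $\Gamma_i$ and $\Gamma_j$ normalize each other and intersect trivially, so they commute.

Finally, put $L_j=D_1\cdots D_j$. By \eqref{index}, $L_{j-1}\Gamma_j$ has finite index in $L_j$. By induction, so does $\Gamma_1\cdots\Gamma_j$. The group $L_r$ has finitely many orbits on the $O$-orbit of $(\mu_1,\dots,\mu_r)$, on which $O$ acts freely by Proposition \ref{rigid}. Hence $L_r$ has finite index in $O$. This completes the proof of Theorem \ref{main}. \qed

\section{Free products}

The corollaries follow from properties of the group $\Sigma=\Sigma(C)$ attached to the free product $G=Z_1*\cdots*Z_n$. The formula for multiplication exhibits two subgroups of it. The tuples with $g_i\in Z_1Z_i$ for $i\geq2$ form a subgroup
\begin{equation}\label{A1}
Z_1^{\,n-1}\times Z_2\times\dots\times Z_n,
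\end{equation}
and those with $g_2=1$ and $g_i\in Z_1*Z_2$ for $i\geq3$ form a subgroup
\begin{equation}\label{A2}
(Z_1*Z_2)^{n-2}.
\end{equation}
If $G=Z_1$, then \eqref{A1} is clearly all of $\Sigma$. The same is true if $n=2$; compare \cite[Lemma 6.1]{Ba}. To see this, suppose that both factors are nontrivial and that $g_2\notin Z_1Z_2$. Then the fixed vertices of $Z_1$ and $g_2Z_2g_2^{-1}$ in the Bass--Serre tree of $Z_1*Z_2$ are not adjacent. The subgroup which they generate therefore has no element of translation length $2$, and is not $G$.

\begin{proof}[Proof of Corollary \ref{finite}]
By Theorem \ref{main}, $\Out(W)$ is infinite exactly when some $\Sigma(C)$ is. If one of the stated conditions holds, then after renumbering either $Z_1$ is infinite, or $n\geq3$ and $Z_1*Z_2$ is infinite. So \eqref{A1} or \eqref{A2} is infinite. If neither holds, then either $G$ is finite, or $n=2$ and both factors are finite. In both cases $\Sigma$ is finite.

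For the last assertion, let $A$ be $H_1$ or $H_1*_PH_2$, according to which condition holds, and write \eqref{amalgam} as $A*_PB$. By (P2), some $z\in Z_A(P)$ has infinite order in $G$. The Dehn twist by $z$ acts on $\sx$ as an element of infinite order in $\Sigma$. By Proposition \ref{one}(b), it has infinite order in $\Out(W)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dim}]
An extension of groups of type FP is of type FP, and cohomological dimension over a field is additive in such an extension \cite[Theorem 5.5]{Bi}. Put $d_i=\vcd_kZ_i$ and $d=\vcd_kG$. By Theorem \ref{main}, $\Sigma$ is virtually torsion-free, and it is enough to show that it is virtually of type FP with
\begin{equation}\label{sigmadim}
\vcd_k\Sigma=(n-2)d+\sum_id_i .
\end{equation}

By (P4), each of $G,Z_1,\dots,Z_n$ has the form $N_{W'}(P')/P'$, where $P'$ is a finite parabolic subgroup of a Coxeter group $W'$. It acts properly and cocompactly on the fixed set of $P'$ in the Davis complex of $W'$, which is convex and hence contractible \cite{Da}. So these groups are virtually of type FP.

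Let $Z_1,\dots,Z_l$ be the nontrivial factors. If $l\leq1$ or $n=2$, then $\Sigma$ is \eqref{A1}, and we are done. Otherwise, forgetting the last $n-l$ entries is a split surjection onto $\Sigma(Z_1,\dots,Z_l)$ with kernel $G^{n-l}$. We may thus assume that $l=n\geq3$, in which case $d=\max(1,d_1,\dots,d_n)$. The lower bound in \eqref{sigmadim} comes from \eqref{A2} if all factors are finite, and otherwise from \eqref{A1}, numbered so that $d_1=d$.

For the upper bound, consider the minimal $G$-trees with trivial edge stabilizers in which the nontrivial vertex stabilizers are the conjugates of the $Z_i$, and all other vertices have valence at least $3$. Their isomorphism classes, ordered by collapse, form a poset whose realization is contractible \cite{GL1}. The group $\Sigma$ acts on it through $g\mapsto\theta_g$. The quotient of each tree by $G$ is a finite tree with vertices labeled $1,\dots,n$, say of valences $a_i\geq1$, and $t$ unlabeled vertices. Counting edges gives
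\[
\sum_i(a_i-1)\leq n-2-t .
\]
A lift of the quotient expresses $G$ as a free product of conjugates of the $Z_i$. So trees with the same labeled quotient lie in the same orbit, and the action is cocompact.

All leaves of the quotient are labeled, so the stabilizer of a tree acts trivially on its quotient. This stabilizer consists of the twists \cite{Le}, one by an element of $Z_i$ for each edge at the vertex $i$. The tuple $g$ records these elements uniquely, so the stabilizer is $\prod_iZ_i^{a_i}$. A simplex with this tree as its largest vertex has the same stabilizer, and has dimension at most $t$. The sum of the dimension of the simplex and that of its stabilizer is thus at most
\[
t+\sum_id_i+(n-2-t)d\leq(n-2)d+\sum_id_i .
\]
The usual criteria for actions on contractible complexes \cite[Chapter VIII]{Br} now show that $\Sigma$ is virtually of type FP, and give \eqref{sigmadim}.

Lastly, let $\Gamma$ be of type FP and of dimension $c$ over $\mathbb Z$. Then $H^c(\Gamma;\mathbb Z\Gamma)$ is a nonzero finitely generated module. It has a simple quotient, which is a vector space over some prime field $k$. For this field $H^c(\Gamma;k\Gamma)=H^c(\Gamma;\mathbb Z\Gamma)\otimes k\neq0$. As the dimension over a field never exceeds $c$, the final assertion follows.
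\end{proof}

\begin{proof}[Proof of Corollary \ref{large}]
Any three or more vertices generate an infinite irreducible Coxeter group. So by (P4), a junction $C$ with $|C|\geq2$ is saturated in $S$, and $\Sigma(C)$ is trivial. The other junctions are the cut vertices, and their factors commute by Theorem \ref{main}.

If the labels are even, no two generators are conjugate. The units of $\{s\}$ are then the sets $K\cup\{s\}$, where $K$ is a component of $\sv\setminus\{s\}$. By \cite{BH2}, the corresponding $Z_i$ is a free product of copies of $\mathbb Z/2$, one for each neighbor of $s$ in $K$. Now apply Corollary \ref{dim}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tits}]
The alternative passes to subgroups, extensions and overgroups of finite index, and it holds for $\Inn(W)$ by linearity. So it suffices to prove it for $\Sigma$. The geometric representation is defined over the integers of a number field. Hence $W$, and with it each $Z_i$, embeds in $H=\mathrm{SL}_q(\mathbb Z)$ for some odd $q\geq3$. As $H$ has trivial center, $\Sigma$ embeds in the automorphism group of the free product of $n$ copies of $H$. The group $H$ is freely indecomposable and linear, and $\Out(H)$ is finite. Horbez \cite{Ho} proved that the automorphism group of a finitely generated group satisfies the alternative whenever its Grushko factors and their outer automorphism groups do, and the result follows.
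\end{proof}

\end{document}
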